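# The exact minimax risk of sparse linear regression with Gaussian design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic minimax prediction risk for $k$-sparse regression with $n$ Gaussian observations in dimension $p$. In units of the noise variance it is
$$(p/k)^{2k/(n-k)}-1 .$$
The sharp value was previously known for isotropic designs with $k\log(p/k)=o(n)$, where the formula reduces to $2k\log(p/k)/n$. Our result allows $k\log(p/k)$ to be comparable to or larger than $n$, and it covers a large class of correlated designs. One estimator attains the upper bound for all covariance matrices, without knowing the covariance or the noise level. Another uses Song's observation that a shrinkage prior with tail order close to one gives sharp constants in the sequence model. Both estimators run least squares on the span of posterior draws made at increasing sample sizes.

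## 1. The problem and previous results

We observe $n$ independent copies of $(x,y)$, where
$$x\sim N(0,\Sigma),\qquad y=x^\top\beta+\sigma\xi,\qquad \xi\sim N(0,1)\text{ independent of }x .$$
Here $\Sigma$ is a positive definite $p\times p$ matrix, and $\beta$ lies in the set $\Theta_k$ of vectors with at most $k$ nonzero entries. The size of these entries is unrestricted. Put $|b|_\Sigma^2=b^\top\Sigma b$. The *risk* of a possibly randomized estimator is $E|\hat\beta-\beta|_\Sigma^2/\sigma^2$. Define
$$R(\Sigma)=\inf_{\hat\beta}\sup_{\beta\in\Theta_k}\text{risk},\qquad R_*=\inf_{\hat\beta}\sup_{\beta\in\Theta_k,\ \Sigma,\ \sigma}\text{risk}.$$
In $R(\Sigma)$ the estimator knows $\Sigma$ and $\sigma$. In $R_*$ it knows neither, so $R(\Sigma)\le R_*$. Note that $R(I)$ is also the minimax squared Euclidean error. Throughout,
$$H=k\log(p/k).$$

To my knowledge, the best previous results are the following.

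* **Sharp value when $H=o(n)$ and $\Sigma=I$.** Su and Candès [2] found the constant 2 for the loss in probability. Guo, Ghosh, Weng and Maleki [3] proved that $R(I)\sim 2H/n$ if $k/p\to0$ and $H/n\to0$. They leave more general settings open.
* **Bounds with unspecified constants.** Verzelen [4] bounded $\sup_\Sigma R(\Sigma)$ above and below by expressions $C_1(H/n)\exp(C_2H/n)$, for instance when $k\le\min(p^{1/3},n/5)$ and $p\ge n$. The constants in the two bounds differ, including the one in the exponent. He calls the exact dependence on $\Sigma$ a challenging question.
* **Discrete signals.** For binary $\beta$ and $\Sigma=I$, Reeves, Xu and Zadik [5] located a recovery threshold at $n=2H/\log(1+k/\sigma^2)$. Their converse assumes $k\le p^{1/2-\delta}$ and large $k/\sigma^2$. Luneau, Barbier and Macris [6] computed Bayes errors for finitely supported amplitudes. Such results give lower bounds on $R(I)$ in their ranges, but no upper bound over $\Theta_k$.

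## 2. New results

Let $\kappa(\Sigma)$ be the largest eigenvalue of the correlation matrix of $x$.

**Theorem 1.** Let $n\to\infty$ and $k/p\to0$.

(a) Suppose that $k=o(n)$, $H=o(n^{5/4})$ and $k\log\kappa(\Sigma)=o(\min(n,H))$. Then
$$R(\Sigma)\sim R_*\sim (p/k)^{2k/(n-k)}-1 .$$

(b) Suppose only that $\limsup k/n<1$ and $\log\kappa(\Sigma)=o(\log(p/k))$. Then
$$\log(1+R(\Sigma))\sim\log(1+R_*)\sim\frac{2H}{n-k}.$$

For example, if $H/n\to\delta\in(0,\infty)$, the minimax risk tends to $e^{2\delta}-1$ whenever $\kappa(\Sigma)=(p/k)^{o(1)}$. Equivalently, a fixed risk $D$ requires $n\sim 2H/\log(1+D)$ observations. In the range of (a), the identity is an asymptotically least favourable covariance, and not knowing $\Sigma$ and $\sigma$ costs nothing in the worst case. Part (b) identifies the constant in Verzelen's exponent, with no upper limit on $p$.

The upper bounds are nonasymptotic. Below, $C$ and $c$ are positive universal constants that may change from line to line. Fix $\varepsilon$ and an integer $\bar k\ge1$ with
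$$0<\varepsilon\le 1/40,\qquad n\ge10\varepsilon^{-4},\qquad \bar k\le(1-10\varepsilon)n,$$
and put
$$\lambda=1-\varepsilon,\qquad\alpha=1/\lambda,\qquad n'=n-\bar k-8\varepsilon n .$$

**Theorem 2.** There are two explicit estimators, neither of which uses $k$ or $\Sigma$, with the following properties for all $1\le k\le\min(\bar k,p/4)$ and all $\beta\in\Theta_k$.

(i) The first uses $\sigma$ and a continuous shrinkage prior of tail order $\alpha$. If the spectrum of $\Sigma$ lies in $[\varepsilon,1/\varepsilon]$, then
$$\log(1+\text{risk})\le\frac{2\alpha H+Ck\log(1/\varepsilon)+C\varepsilon^{-4}}{n'} .$$

(ii) The second does not use $\sigma$. For every $\Sigma$ and $\sigma$,
$$\log(1+\text{risk})\le\frac{2H+Ck+k\log\min(1/\varepsilon,n/k)+C\varepsilon^{-4}}{n'} .$$

If $H=O(n)$ and $k/p\to0$, the choice $\bar k=\lfloor\varepsilon n\rfloor$ makes both estimators minimax up to a factor that tends to 1 as $\varepsilon\downarrow0$. No knowledge of the sparsity is then needed.

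**Methods and related work.** Song [1] showed in the normal means model that a prior with tails $|t|^{-\alpha}$, and a power of a Beta variable as global scale, contracts with the sharp constant as $\alpha\downarrow1$. The reason is that a signal coordinate costs $\alpha\log(p/k)$ in log prior mass, plus only the logarithm of its size. He conjectured a similar contraction theorem for nearly orthogonal designs, but did not consider the value of the minimax risk in regression.

We use his construction in (i). In (ii), which gives the upper bounds in Theorem 1, we use a linearly invariant prior with the same leading cost. The main new tool is Proposition 4, which converts a prior cost $K$ into a risk of about $e^{2K/n}-1$ without losing a constant. It combines fractional posteriors [7, 8] and the telescoping of marginal likelihoods [9] with a projection step. The lower bound uses the block prior of sparse superposition codes [10] and the familiar decomposition by support overlap (see [11]).

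## 3. A Gaussian calculation

Our estimators are scale equivariant, so we take $\sigma=1$ in all proofs. For $\theta=(b,s)$, let $f_\theta(y|x)$ be the $N(x^\top b,s^2)$ density, and let $f_*=f_{(\beta,1)}$. For a subspace $V\subset\mathbb R^p$, let $\beta_V$ be the $\Sigma$-orthogonal projection of $\beta$ on $V$. Put
$$v(V)=1+|\beta-\beta_V|_\Sigma^2,\qquad g_V=f_{(\beta_V,\sqrt{v(V)})}.$$

**Lemma 3.** Let $\theta=(b,s)$, $d=|b-\beta|_\Sigma$ and $0<t<1$. Expectations are over one observation.

(a) $E(f_\theta/f_*)^t\le(1+(1-t)d^2)^{-t/2}\le(1+d^2)^{-t(1-t)/2}$.

(b) $E(f_\theta/g_V)^\lambda\le\big(v(V)/v(V+\mathbb Rb)\big)^{\lambda/(2\varepsilon)}$.

(c) If $td^2\le1/4$ and $\omega=1-s^{-2}\in[0,1/2]$, then $E(f_*/f_\theta)^t\le\exp\{t(2d^2+\omega^2)\}$.

Part (b) says that a parameter can outpredict $g_V$ only if adding it to $V$ brings $V$ closer to $\beta$.

*Proof.* Write $v=v(V)$, $e=y-x^\top b$ and $z=(y-x^\top\beta_V)/\sqrt v$. Then $z$ is standard normal and $Ee^2=1+d^2$. Put
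$$\gamma=E(ez),\qquad Q=(1-t)(1+d^2)+t\gamma^2 .$$
Tilting the law by $\exp(tz^2/2)$ has normalizing constant $(1-t)^{-1/2}$ and gives $e$ the variance $Q/(1-t)$. Hence
$$E(f_\theta/g_V)^t=(v/s^2)^{t/2}\,(1-t+tQ/s^2)^{-1/2}.\tag{1}$$
By the weighted AM–GM inequality, this is at most $(v/Q)^{t/2}$.

(a) Take $V=\mathbb R^p$. Then $v=\gamma=1$ and $Q=1+(1-t)d^2$. The second inequality is Bernoulli's.

(b) Let $V'=V+\mathbb Rb$, $v'=v(V')$ and $r=v/v'\ge1$. Put $w=\beta_{V'}-b$ and $u=\beta_{V'}-\beta_V$. Both lie in $V'$, so
$$1+d^2=v'+|w|_\Sigma^2,\qquad |u|_\Sigma^2=v-v',\qquad \gamma\sqrt v=v'+w^\top\Sigma u .$$
The last identity and Cauchy–Schwarz give
$$v'^2\le(\lambda\gamma^2+\varepsilon|w|_\Sigma^2)\Big(\frac v\lambda+\frac{v-v'}\varepsilon\Big)=(\lambda\gamma^2+\varepsilon|w|_\Sigma^2)\frac{v'(r-\lambda)}{\lambda\varepsilon}.$$
With $t=\lambda$, it follows that
$$Q\ge\varepsilon v'+\frac{\lambda\varepsilon v'}{r-\lambda}=\frac{\varepsilon v}{r-\lambda}.$$
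Thus $v/Q\le1+(r-1)/\varepsilon\le r^{1/\varepsilon}$.

(c) Formula (1) also holds with $-t$ in place of $t$, provided the last bracket is positive. For $V=\mathbb R^p$, that bracket is
$$1+t\omega-t(1+t)d^2/s^2\ge(1+t\omega)(1-2td^2)>0 .$$
So the logarithm of the expectation is at most
$$-\tfrac t2\log(1-\omega)-\tfrac12\log(1+t\omega)-\tfrac12\log(1-2td^2)\le t\omega^2+2td^2.\qquad∎$$

## 4. Least squares on the span of posterior draws

Let $h=\lceil\varepsilon n\rceil$ and $N=\lfloor\varepsilon^2h\rfloor$. Split the sample into

* a block $B_0$ of size $m=\bar k+3h$;
* a block $B_1$ of size $h$;
* a final block of size $h$;
* as many blocks $B_2,\dots,B_L$ of size $N$ as fit in the remainder.

The assumptions on $\varepsilon,n,\bar k$ give $N\ge\varepsilon^3n/2$ and $5h+N\le6\varepsilon n$. Therefore
$$L\le2\varepsilon^{-3},\qquad L+1\le h/2,\qquad A:=\tfrac12\lambda^2(L-1)N\ge n'/2\ge2/\varepsilon.\tag{2}$$

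Let $\rho_0$ be a probability distribution for $\theta=(b,s)$ that depends on the data only through $B_0$. For $1\le l\le L$, define
$$\rho_l(d\theta)\propto\rho_0(d\theta)\prod_{i\in B_1\cup\dots\cup B_l}f_\theta(y_i|x_i)^\lambda .$$

**The estimator.** Draw $\theta_l=(b_l,s_l)$ from $\rho_l$ for $l=1,\dots,L$, independently given the data. Let $V_l=\operatorname{span}(b_1,\dots,b_l)$. Output the least squares estimator over $V_L$, computed from the final block.

For the analysis, put
$$\ell_l(\theta)=\prod_{i\in B_l}\Big(\frac{f_\theta}{f_*}(y_i|x_i)\Big)^\lambda,\qquad Z_l=\int\ell_1\cdots\ell_l\,d\rho_0,\qquad Z_0=1 .$$
Define the *cost* of $\rho_0$ by
$$K=\varepsilon^{-1}\log EZ_L^{-\varepsilon}.$$
Since $EZ_L\le1$, Jensen's inequality gives $K\ge0$.

**Proposition 4.** For every $\rho_0$, $\beta$ and $\Sigma$,
$$\log(1+\text{risk})\le\frac{2K+4\varepsilon^{-4}}{n'}.$$

*Proof.* Let $v_l=v(V_l)$, so that $v_1\ge\dots\ge v_L\ge1$. Let $\mathcal F_l$ be generated by the blocks $B_0,\dots,B_l$ and the draws $\theta_1,\dots,\theta_l$.

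We have $(Z_l/Z_{l-1})\rho_l=\ell_l\,\rho_{l-1}$. So for any nonnegative function $\psi(\theta)$ determined by $\mathcal F_{l-1}$ and $B_l$,
$$E\Big[\frac{Z_l}{Z_{l-1}}\psi(\theta_l)\,\Big|\,\mathcal F_{l-1}\Big]=\int E[\ell_l(\theta)\psi(\theta)\mid\mathcal F_{l-1}]\,\rho_{l-1}(d\theta).\tag{3}$$

Put $a_1=Z_1v_1^{\varepsilon\lambda h/2}$. For $l\ge2$, put
$$G_l=\prod_{i\in B_l}\frac{f_*}{g_{V_{l-1}}}(y_i|x_i),\qquad a_l=\frac{Z_l}{Z_{l-1}}G_l^\lambda\Big(\frac{v_l}{v_{l-1}}\Big)^{\lambda N/(2\varepsilon)},\qquad a_l'=G_l^{-\varepsilon}v_{l-1}^{\varepsilon\lambda N/2}.$$
Each $a_l$ and $a_l'$ is $\mathcal F_l$-measurable and has conditional expectation at most 1 given $\mathcal F_{l-1}$:

* For $a_1$, use (3), the bound $v(\mathbb Rb)\le1+|b-\beta|_\Sigma^2$, and Lemma 3(a) with $t=\lambda$.
* For $a_l$ with $l\ge2$, use (3) and Lemma 3(b). Note that $\ell_l(\theta)G_l^\lambda=\prod_{B_l}(f_\theta/g_{V_{l-1}})^\lambda$.
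* For $a_l'$, use Lemma 3(a) with $t=\varepsilon$ and $f_\theta=g_{V_{l-1}}$.

Hence $E\prod a_l\le1$ and $E\prod a_l'\le1$. Since $\varepsilon+\lambda=1$, Hölder's inequality gives
$$E\Big[\big(\textstyle\prod a_l\big)^\varepsilon\big(\prod a_l'\big)^\lambda\Big]\le1 .$$
The factors $G_l$ cancel. The integrand equals
$$Z_L^\varepsilon\;v_1^{\varepsilon^2\lambda h/2}\,(v_L/v_1)^{\lambda N/2}\prod_{l=2}^Lv_{l-1}^{\varepsilon\lambda^2N/2},$$
which is at least $Z_L^\varepsilon v_L^{\varepsilon A}$ because $\varepsilon^2h\ge N$. By Cauchy–Schwarz,
$$Ev_L^{\varepsilon A/2}\le(EZ_L^\varepsilon v_L^{\varepsilon A})^{1/2}(EZ_L^{-\varepsilon})^{1/2}\le e^{\varepsilon K/2}.$$
As $\varepsilon A/2\ge1$, Jensen's inequality yields $Ev_L\le e^{K/A}\le e^{2K/n'}$.

Finally, condition on $V_L$, and let $j\le L$ be its dimension. In the final block, $y-x^\top\beta_{V_L}$ is $N(0,v_L)$ and independent of $(x^\top b)_{b\in V_L}$. The formula for the mean of an inverse Wishart matrix gives
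$$1+E\big[|\hat\beta-\beta|_\Sigma^2\mid V_L\big]=v_L\Big(1+\frac j{h-j-1}\Big)\le v_L\Big(1+\frac4{\varepsilon^4n}\Big),$$
where we used (2). Take expectations and logarithms. ∎

## 5. Proof of Theorem 2

It remains to bound the cost of two priors. Fix a set $S\supset\operatorname{supp}\beta$ of size $k$.

### 5.1 The shrinkage prior

Define a prior $\Pi$ as follows. Draw $w\sim\mathrm{Beta}(1,p)$ and put $\tau=w^{\alpha/(\alpha-1)}$. Given $\tau$, draw $\gamma_1,\dots,\gamma_p$ independently from the density
$$\pi_\tau(t)=\tfrac{\alpha-1}2\,\tau^{\alpha-1}(\tau+|t|)^{-\alpha}.$$
Set $b=\sigma\gamma/\sqrt n$ and $s=\sigma$. This is Song's construction with a double Pareto shape. Take $\rho_0\propto\Pi\prod_{B_0}f_\theta^\lambda$.

Then $Z_L=Z^+/Z^-$, where
$$Z^-=\int\prod_{B_0}(f_\theta/f_*)^\lambda\,d\Pi,\qquad Z^+=\int\prod_{B_0\cup\dots\cup B_L}(f_\theta/f_*)^\lambda\,d\Pi .$$
By Hölder's inequality,
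$$K\le\log EZ^-+\frac\lambda\varepsilon\log E(Z^+)^{-\varepsilon/\lambda}.\tag{4}$$
Put $\gamma^*=\sqrt n\beta$ and $J=\alpha\sum_{j\in S}\log(1+|\gamma_j^*|)$. The quantity $J$ is unbounded over $\Theta_k$, but it will cancel between the two terms of (4).

**The second term.** Let $U$ be the event, under $\Pi$, that

* $w\in[k/(2p),k/p]$,
* $|\gamma_j-\gamma_j^*|\le\varepsilon$ for $j\in S$, and
* $|\gamma_j|\le\varepsilon w$ for $j\notin S$.

The first condition has probability at least $\frac12e^{-2k}$. Fix such a $w$. A coordinate outside $S$ violates its condition with probability at most
$$(\tau/(\varepsilon w))^{\alpha-1}=w\,\varepsilon^{-(\alpha-1)}\le2w .$$
So all of these coordinates comply with probability at least $(1-2w)^p\ge e^{-4k}$. Since $\alpha-1\ge\varepsilon$ and $\tau+\varepsilon\le1$, a coordinate in $S$ complies with probability at least $\varepsilon^2(k/(2p))^\alpha(1+|\gamma_j^*|)^{-\alpha}$. Thus
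$$-\log\Pi(U)\le\alpha H+J+Ck\log(1/\varepsilon).$$

On $U$ we have $|\gamma-\gamma^*|^2\le2\varepsilon^2k$, so $|b-\beta|_\Sigma^2\le2\varepsilon k/n$. Restrict the integral $Z^+$ to $U$ and apply Jensen's inequality:
$$(Z^+)^{-\varepsilon/\lambda}\le\Pi(U)^{-\varepsilon/\lambda}\int\prod_{B_0\cup\dots\cup B_L}(f_*/f_\theta)^\varepsilon\,d\Pi(\theta\mid U).$$
Lemma 3(c) now gives
$$\frac\lambda\varepsilon\log E(Z^+)^{-\varepsilon/\lambda}\le\alpha H+J+Ck\log(1/\varepsilon).\tag{5}$$

**The first term.** By Lemma 3(a),
$$EZ^-\le\int(1+\varepsilon|b-\beta|_\Sigma^2)^{-\lambda m/2}\,d\Pi .$$
Write $d_j=\gamma_j-\gamma_j^*$. The choice of $m$ ensures $\lambda m\ge\alpha k$ and $\lambda^2m\ge\varepsilon n$. Also $|b-\beta|_\Sigma^2\ge(\varepsilon/n)\sum_Sd_j^2$. Bernoulli's inequality with exponent $\lambda m/(\alpha k)$, followed by AM–GM, gives
$$(1+\varepsilon|b-\beta|_\Sigma^2)^{\lambda m/2}\ge\Big(1+\frac{\varepsilon^3}k\sum_{j\in S}d_j^2\Big)^{\alpha k/2}\ge\prod_{j\in S}(\varepsilon^3/2)^{\alpha/2}(1+|d_j|)^\alpha .$$

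We claim that for all $\tau\le1$ and all real $z$,
$$\int(1+|t-z|)^{-\alpha}\pi_\tau(t)\,dt\le C(1+|z|)^{-\alpha}.$$
This is trivial for $|z|\le1$, so let $|z|>1$. The region $|t-z|\ge|z|/2$ contributes at most $(1+|z|/2)^{-\alpha}$. On its complement, $\pi_\tau(t)\le\frac{\alpha-1}2(|z|/2)^{-\alpha}$, while $(1+|t-z|)^{-\alpha}$ has total integral $2/(\alpha-1)$. This proves the claim.

The coordinates are independent given $\tau$, so
$$\log EZ^-\le-J+Ck\log(1/\varepsilon).\tag{6}$$
By (4)–(6), $K\le\alpha H+Ck\log(1/\varepsilon)$. Proposition 4 gives (i).

### 5.2 The invariant prior

We now use $B_0$ as a training sample, in the spirit of [12]. Consider a set $T$ with $1\le|T|\le\min(\bar k,p)$, and regress $y$ on $x_T$ in $B_0$. Let $\hat b_T$ be the least squares estimate, $\Gamma_T$ the Gram matrix, and $\hat s_T^2$ the residual sum of squares divided by $m-|T|$. Define $\rho^T$ by
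$$\log s=\log\hat s_T+W/\sqrt n,\qquad b\mid s\sim N(\hat b_T,s^2\Gamma_T^{-1})\ \text{ on }\mathbb R^T,$$
where $W$ is standard Cauchy. Let $\rho_0$ be the mixture of the $\rho^T$ with weights proportional to $2^{-|T|}\binom p{|T|}^{-1}$. The weight of $S$ is at least $e^{-H-Ck}$.

The distribution $\rho^S$ is equivariant under linear changes of coordinates in $\mathbb R^S$. So in analysing it we may assume $\Sigma_{SS}=I$. Write $\Gamma=\Gamma_S$ and $\hat s=\hat s_S$, and let
$$U=\{(b,s):\ b\in\mathbb R^S,\ |b-\beta|_\infty\le n^{-1/2},\ 0\le\log s\le n^{-1/2}\}.$$
On $U$ we have $d^2\le k/n$ and $\omega^2\le4/n$, in the notation of Lemma 3. Restrict $Z_L$ to $U$. Jensen's inequality and Lemma 3(c), applied conditionally on $B_0$, give
$$K\le H+Ck+\varepsilon^{-1}\log E\rho^S(U)^{-\varepsilon}.\tag{7}$$

The interval for $s$ has mass at least $c/(1+n\log^2\hat s)$. The average of $(b-\hat b_S)^\top\Gamma(b-\hat b_S)$ over the cube is $\operatorname{tr}\Gamma/(3n)+\chi$, where
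$$\chi=(\hat b_S-\beta)^\top\Gamma(\hat b_S-\beta)\sim\chi_k^2 .$$
Using $1\le s^2\le2$ and Jensen's inequality on the cube, we obtain
$$\rho^S(U)^{-1}\le C^k\,(1+n\log^2\hat s)\cdot e^{\operatorname{tr}\Gamma/(6n)}\cdot e^{\chi/2}\cdot\det(\Gamma/n)^{-1/2}.$$
The four random factors satisfy the following bounds.

* Since $(m-k)\hat s^2\sim\chi^2_{m-k}$, we have $E(1+n\log^2\hat s)\le1+Cn/(m-k)\le C/\varepsilon$.
* Since $\operatorname{tr}\Gamma\sim\chi^2_{mk}$ and $m\le n$, we have $Ee^{\operatorname{tr}\Gamma/(6n)}\le e^k$.
* $(Ee^{\chi/4})^2=2^k$.
* By the Bartlett decomposition, $E\det(\Gamma/n)^{-1}=\prod_{j=0}^{k-1}n/(m-j-2)$. This is at most $\min(1/\varepsilon,en/k)^k$, because $m-j-2\ge\max(\varepsilon n,k-j)$.

As $4\varepsilon\le1/2$, Hölder's inequality and (7) give
$$K\le H+Ck+\tfrac k2\log\min(1/\varepsilon,n/k)+\log(1/\varepsilon).$$
Proposition 4 gives (ii). ∎

## 6. The lower bound

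**Proposition 5.** Let $1\le k\le n-2$ and $0<\eta\le1/10$, and let $M\ge2$ be an integer. Suppose some principal submatrix of $\Sigma$ of order $kM$ has spectrum in $[1-\eta,1]$. Let $a>0$ and $\mu=a^2/(1+a^2)$. Assume that $k\le2n\mu$ and
$$\Delta:=k\log M-\frac{n-k}2\log(1+a^2)>0 .$$
Then
$$R(\Sigma)\ge(1-\eta)^3a^2\Big(1-C\,\frac{\eta\mu n+k/\eta}\Delta\Big).$$

*Proof.* Split the $kM$ coordinates into $k$ groups of size $M$. Under the prior $\pi$, independently in each group, one uniformly chosen coordinate is nonzero, with value uniform on $[(1-\eta)a/\sqrt k,\ a/\sqrt k]$. All other coordinates are zero. The posterior involves only these $kM$ columns, so we discard the others.

Write $X,Y$ for the design matrix and the response vector. Write $\varphi_v$ for the $N(0,vI)$ density in any dimension. Put $\bar v=1+a^2$.

**Step 1: reduction to the overlap.** Let $\beta\sim\pi$, and let $\beta'$ be a posterior draw. Let $\hat T\subset\{1,\dots,k\}$ be the set of groups in which the two choose the same coordinate. The Bayes risk is $\frac12E|\beta-\beta'|_\Sigma^2$, so
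$$R(\Sigma)\ge(1-\eta)^3a^2\,(1-E|\hat T|/k).\tag{8}$$

Let $P=\int\varphi_1(Y-Xb)\,\pi(db)$. Let $P_T$ be the part of this integral over those $b$ whose chosen coordinates agree with those of $\beta$ exactly in the groups $T$. Given $(\beta,X,Y)$, the law of $\hat T$ is $(P_T/P)_T$, which has entropy at most $k\log2$. Also $E\log(P/\varphi_{\bar v}(Y))\ge0$, because $P$ is the density of $Y$ given $X$. Hence
$$E\log\frac{P_{\hat T}}{\varphi_{\bar v}(Y)}\ge-k\log2 .\tag{9}$$

**Step 2: a bound for each $T$.** Fix $\beta$ and $T$, and put $t=|T|$ and $u=t/k$. Let $X_T$ consist of the $t$ columns that $\beta$ uses in the groups $T$, and let $\Gamma_T=X_T^\top X_T$. Let $O$ be an $(n-t)\times n$ matrix, determined by $X_T$, whose rows are an orthonormal basis of the orthogonal complement of these columns. Put $v_T=\operatorname{Var}(y\mid x_T)$.

The conditional covariance of the other coordinates of $x$ given $x_T$ is a Schur complement, so its spectrum also lies in $[1-\eta,1]$. Therefore
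$$1-3\eta\mu\le\frac{v_T}{1+(1-u)a^2}\le1 .\tag{10}$$
If $b$ contributes to $P_T$, then outside the groups $T$ the vectors $b$ and $\beta$ have disjoint supports and squared norms at most $(1-u)a^2$. So $\gamma_b=\operatorname{Cov}(y,x^\top b\mid x_T)/v_T$ satisfies
$$|\gamma_b|\le\eta(1-u)a^2/v_T\le2\eta\mu .$$

Bound the prior density of each of the $t$ shared amplitudes by $\sqrt k/(\eta a)$, and integrate these amplitudes over all of $\mathbb R^t$. This gives
$$P_T\le M^{-t}\Big(\frac{\sqrt k}{\eta a}\Big)^t(\det\Gamma_T)^{-1/2}\,\varphi_{v_T}(OY)\,W_T,\qquad W_T=E_b\frac{\varphi_1(OY-OXb)}{\varphi_{v_T}(OY)}.\tag{11}$$
Here $E_b$ averages over the groups outside $T$, conditioned to disagree with $\beta$.

Given $X_T$ and $b$, the $n-t$ coordinate pairs of $(OY,OXb)$ are independent and centred Gaussian. In each pair the first entry has variance $v_T$. The second is $\gamma_b$ times the first, plus independent noise of some variance $\nu$. Each pair contributes to the expectation of the ratio in (11) the factor
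$$\int\varphi_{1+\nu}((1-\gamma_b)z)\,dz=(1-\gamma_b)^{-1}.$$
Hence $EW_T\le e^{4\eta\mu n}$.

Next let $r=Y-E[Y\mid X_T]$. It is $N(0,v_TI_n)$ and independent of $X_T$, and $OY=Or$. So $|OY|^2=|r|^2-v_T\chi_T$ with $\chi_T\sim\chi_t^2$. Put
$$F_T=\tfrac12\big(|Y|^2/v_\emptyset-|r|^2/v_T\big).$$
The correlation of $Y_i$ and $r_i$ is $(v_T/v_\emptyset)^{1/2}$. Factoring the difference of squares shows that $F_T$ has the law of $\varrho\sum_{i\le n}\zeta_i\zeta_i'$. Here the $\zeta_i,\zeta_i'$ are independent standard normal, and $\varrho^2=1-v_T/v_\emptyset\le\mu$. Thus
$$Ee^{\eta F_T}=(1-\eta^2\varrho^2)^{-n/2}\le e^{\eta^2\mu n}.$$

Since $v_\emptyset\le\bar v$, inequality (11) gives
$$\log\frac{P_T}{\varphi_{\bar v}(Y)}\le-t\log M+\frac{n-t}2\log\frac{\bar v}{v_T}+\frac t2\log\frac{2\pi k}{\eta^2\mu n}+\Xi_T,\tag{12}$$
where
$$\Xi_T=\log W_T+F_T+\tfrac12\chi_T-\tfrac12\log\det(\Gamma_T/n).$$

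**Step 3: the random terms.** We have $Ee^{\chi_T/4}\le2^{k/2}$ and
$$E\det(\Gamma_T/n)^{-1}\le(1-\eta)^{-t}\prod_{j=0}^{t-1}\frac n{n-2-j}\le C^k .$$
The last step uses $\prod_{j<t}(n-2-j)\ge((n-2)/e)^t$.

For any random variables $\xi_T$ and any $q>0$, we have $E\max_T\xi_T\le q^{-1}\log\sum_TEe^{q\xi_T}$. Apply this to the four terms of $\Xi_T$, with $q=1,\eta,\frac12,2$ respectively. There are $2^k$ sets $T$, so
$$E\max_T\Xi_T\le C(\eta\mu n+k/\eta).$$

**Step 4: the deterministic terms.** Since $k\le2n\mu$, the third term on the right of (12) is at most $Ck/\eta$. Let $D(u)=-\frac12\log(1-u\mu)$. By (10), the second term is at most $(n-t)D(u)+3\eta\mu n$.

The function $D$ is convex, with $D(0)=0$ and $D(1)=\frac12\log(1+a^2)$. Also $(1-u)D(u)\le1$. Hence
$$(n-t)D(u)=(n-k)D(u)+k(1-u)D(u)\le u\,\frac{n-k}2\log(1+a^2)+k .$$
Inserting these bounds in (12) and using (9), we get
$$\Delta\,E|\hat T|/k\le C(\eta\mu n+k/\eta).$$
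Together with (8), this proves the proposition. ∎

## 7. Proof of Theorem 1

Put $z=2H/(n-k)$. Let $\Lambda=\min(n,H)$ in case (a), and $\Lambda=H$ in case (b). In both cases,
$$k(1+\log\kappa(\Sigma))=o(\Lambda).$$
We will use the elementary inequality
$$e^z\min(1,z)\le2(e^z-1).\tag{13}$$

**Upper bounds.** Apply Theorem 2(ii) with $\bar k=k$. For (b), fix a small $\varepsilon$, let $n\to\infty$, and then let $\varepsilon\downarrow0$. This gives $\log(1+R_*)\le(1+o(1))z$.

For (a), take $\varepsilon=(H/k)^{-1/5}$ when $H\le n$, and $\varepsilon=H^{-1/5}$ when $H>n$. Then $\varepsilon\to0$ and
$$\varepsilon H+\varepsilon^{-4}+k\log\min(1/\varepsilon,n/k)=o(\Lambda).$$
For $H>n$ this uses $H^{4/5}=o(n)$ and $k=o(n)$. Hence $\log(1+R_*)\le z+o(\min(1,z))$. By (13), $R_*\le(1+o(1))(e^z-1)$.

**Lower bounds.** We use the following consequence of the paving theorem of Marcus, Spielman and Srivastava [13]. Statements of this kind go back to Bourgain and Tzafriri [14].

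> For $0<\delta<1$, every symmetric $p\times p$ matrix $\mathsf A$ with zero diagonal has a principal submatrix of order at least $c\delta^4p$ and operator norm at most $\delta\|\mathsf A\|$.

Rescaling the covariates does not change $R(\Sigma)$, so assume that $\Sigma$ has unit diagonal. Then $\|\Sigma-I\|\le\kappa=\kappa(\Sigma)$. Fix a small $\zeta>0$ and put $\eta=\zeta^2$. Apply the quoted result to $\Sigma-I$ with $\delta=\eta/(2\kappa)$, and then divide $\Sigma$ by $1+\eta/2$. We obtain the submatrix required in Proposition 5, with
$$M=\lfloor c(\eta/\kappa)^4p/k\rfloor\to\infty,\qquad k\log M\ge H-o(\Lambda).$$

Choose $a$ so that
$$\frac{n-k}2\log(1+a^2)=H-\zeta\Lambda .$$
Then $\Delta\ge(\zeta-o(1))\Lambda$. Since $H/n\le\log(1+a^2)\le z$, for large $n$ we have
$$k/2\le\tfrac12\min(n,H)\le n\mu\le C'\Lambda ,$$
where $C'$ depends only on $\limsup k/n$. Proposition 5 gives
$$R(\Sigma)\ge(1-C''\zeta-o(1))\,a^2,$$
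with $C''$ independent of $\zeta$.

In case (b), $\log(1+a^2)=(1-\zeta)z$. Concavity of the logarithm gives
$$\log(1+R(\Sigma))\ge(1-C''\zeta-o(1))(1-\zeta)z .$$
In case (a), for large $n$, inequality (13) gives
$$e^z-1-a^2=e^z\big(1-e^{-2\zeta\Lambda/(n-k)}\big)\le3\zeta e^z\min(1,z)\le6\zeta(e^z-1).$$
Let $\zeta\downarrow0$ in both cases. Since $R(\Sigma)\le R_*$, the theorem follows. ∎

## 8. Scope

Outside the range of Theorem 1(a), for example when $k$ is proportional to $n$, we obtain only the logarithmic asymptotics of part (b). For $\Sigma\ne I$, the results concern prediction loss and not Euclidean loss. The lower bound needs the stated condition on $\kappa(\Sigma)$, while the upper bound needs no condition on $\Sigma$. We make no claim that the estimators can be computed in polynomial time.
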